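\documentclass[a4paper,10pt]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Small electromagnetic waves in biaxial crystals]{On the lifespan of small electromagnetic waves in non--linear biaxial crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of F.~John and S.~Klainerman, small localised solutions of quadratic quasi--linear wave equations in three dimensions stay small and regular for an exponentially long time. We show that this fails for the Maxwell equations in a biaxial crystal with cubic energy density, and we find the correct time scale. Every solution with data of size $\eps$ in a weighted Sobolev norm has gradient $\mathcal O(\eps)$ up to the time $c\,\eps^{-2}\log^2(1/\eps)$. For a generic non--linearity, and however many derivatives and weights the norm contains, some solution of the same size has a gradient exceeding any prescribed power of $1/\eps$ before the time $C\eps^{-2}\log^2(1/\eps)$, while the field itself still decays at the linear rate. No symmetry is assumed. The cause is conical refraction: it creates a moving focus which traps short waves and raises their frequency exponentially.
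\end{abstract}

\maketitle

\section{Introduction}

A plane electromagnetic wave of small amplitude $\eps$ in a birefringent crystal with cubic energy density steepens into a shock after a time of order $1/\eps$. This was proved by Christodoulou and Perez \cite{CP}, who refined an argument of John \cite{John} and pointed to the problem without plane symmetry as a distant goal. The first question in that problem is how long a small localised wave stays regular when it can spread in all three directions.

For quadratic quasi--linear wave equations the answer is at least $\exp(c/\eps)$ \cite{JK,Kla}; for the formation of shocks in compressible fluids see \cite{Chr07,KWYY}. Much less is known for a biaxial crystal. There are no rotations or boosts, the slowness surface has four conical points, and its curvature vanishes along four circles found by Hamilton \cite{BW,MS}. Liess proved that linear waves decay like $t^{-1/2}$ \cite{Lie91} and obtained global solutions for non--linearities which vanish to high enough order \cite{Lie89}. Anderson \cite{And}, and Klainerman and Wang \cite{KW}, treated anisotropic model systems with cubic terms, and Schippa and Schnaubelt \cite{SS} studied the local problem at low regularity. None of these works covers the long--time effect of the quadratic terms produced by a cubic energy density. To our knowledge, no obstruction to exponentially long regularity was known.

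In this paper we show that the time scale is exactly $\eps^{-2}\log^2(1/\eps)$. Up to a small multiple of this time, all solutions of size $\eps$ are close to linear ones. Before a large multiple of it, some of them have a gradient of size $\eps^{-A}$, with $A$ as large as we please, although the field is then of size about $\eps^2$. The second statement holds unless the cubic part of the energy lies in an explicit subspace of codimension seven. We stress that we measure the lifespan by the size of the gradient. We do not prove that the gradient becomes infinite.

The mechanism differs from the steepening of a plane wave. All wave vectors on a Hamilton circle have the same group velocity $v$. A localised wave therefore has a focus which travels along the line $x=vt$, where its amplitude is $\eps t^{-1/2}$. This wave hardly acts on itself, since its energy passes through the focus and leaves. To a much shorter wave, however, it is a slightly inhomogeneous medium, and this medium can trap rays. The frequency on a trapped ray grows like $\exp(c\,\eps t^{1/2})$, which reaches any power of $1/\eps$ on the time scale above. A ripple which is negligible in the norm of the data is thus compressed and amplified, and a final focusing makes its gradient large.

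The main difficulty is that no high norm of the solution can be controlled during this process. We use two facts in $L^2$ instead. First, we measure the difference of two solutions by the relative energy of Dafermos and DiPerna \cite{Daf,DiP}, as seen by an observer whose velocity is close to $v$ (cf.~\cite{Chr00} for the dependence of the energy on the observer). That energy degenerates precisely on the trapped polarisations, and so yields an almost sharp rate of growth. Second, we test the difference against a Gaussian beam \cite{Ral} for the adjoint equation. Testing against wave packets of growing frequency was used by Jeong and Oh \cite{JO}, and rays of exponentially growing frequency are familiar from the attractors of internal waves \cite{CS}. We also use approximations of high order in the manner of Grenier \cite{Gre}. The dilation field plays the same role as in \cite{And,KW}, and thin slabs of directions are also used to prove decay in \cite{KW}.

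The paper is organised as follows. In Section~\ref{sec:prelim} we describe the characteristic geometry and state our result. Section~\ref{sec:linear} contains the decay estimates and the lower bound on the lifespan. In Section~\ref{sec:background} we construct the wave which provides the trap, and bound the growth of its perturbations. Section~\ref{sec:rays} is devoted to the trapped rays. In Section~\ref{sec:gradient} we construct the beam and complete the proof. Section~\ref{sec:application} checks the hypothesis for particular crystals.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Cauchy problem}

Let $K=\diag(K_1,K_2,K_3)$ with $K_1>K_2>K_3>0$, and let $\chi$ be a symmetric trilinear form on $\R^3$. We write $\chi(D,D')$ and $\chi(D)$ for the vector and the matrix obtained by filling two slots and one slot. The energy density and the electric field are
\[
 \tfrac12D\cdot KD+\tfrac16\chi(D,D,D)+\tfrac12|B|^2,\qquad E=KD+\tfrac12\chi(D,D),
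\]
and the Maxwell equations for $u=(D,B)$ on $\R^3$ read
\begin{equation}\label{eq:maxwell}
 \partial_tD=\curl B,\qquad \partial_tB=-\curl E,\qquad \dv D=\dv B=0 .
\end{equation}
We also write the evolution equations as $\partial_tu=Lu+\mathcal N(u,u)$, where
\[
 Lu=(\curl B,-\curl KD),\qquad \mathcal N(u,u')=\bigl(0,-\tfrac12\curl\chi(D,D')\bigr).
\]
A datum is \emph{admissible} if it is a pair of real, divergence--free Schwartz fields. Its size is measured by
\[
 \norm f_{(N)}=\sum_{|\alpha|\le N}\norm{\jap x^N\partial^\alpha f}_{L^2}.
\]
Fix $\delta_\star>0$ such that $K+\chi(D)\ge K/2$ for $|D|\le2\delta_\star$. There the system is symmetric hyperbolic. By the standard theory \cite{Maj}, a small admissible datum has a unique solution, in either direction of time, which is continuous in every $H^k$. It extends as long as $|D|\le\delta_\star$ and $\norm{\nabla u}_{L^\infty}$ stays bounded. Differences of such solutions propagate with bounded speed.

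\subsection{The slowness surface and the wave surface (cf.~\cite{BW})}

The plane wave $e^{i(\xi\cdot x-\lambda t)}(D,B)$ solves $\partial_tu=Lu$ when $(D,B)$ is an eigenvector, with eigenvalue $\lambda$, of
\[
 \mathcal A(\xi)(D,B)=(-\xi\times B,\ \xi\times KD).
\]
This map is symmetric for the form $D\cdot KD+|B|^2$. On its range $\{\xi\cdot D=\xi\cdot B=0\}$ it has the eigenvalues $\pm\lambda_1,\pm\lambda_2$, where $0<\lambda_1\le\lambda_2$ and the $\lambda_j^2/|\xi|^2$ are the eigenvalues of the quadratic form $K$ on $\xi^\perp$. This form equals $K_2|\cdot|^2$ on exactly two planes, whose unit normals $o_\pm$ are the optic axes. We recall Fresnel's formula
\[
 \lambda_2^2-\lambda_1^2=(K_1-K_3)\,|\xi\times o_+|\,|\xi\times o_-| .
\]
The \emph{slowness surface} $\Sigma=\{\lambda_1=1\}\cup\{\lambda_2=1\}$ is thus algebraic, consists of two Lipschitz radial graphs, and is smooth except at four points on the optic axes. Near a regular point we write $\lambda$ for the eigenvalue which defines it. The second derivatives of a simple eigenvalue are bounded by the inverse of the spectral gap, so
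\begin{equation}\label{eq:hess}
 |\nabla^2\lambda(n)|\le C/\dist(n,\text{singular points}),\qquad n\in\Sigma .
\end{equation}

A \emph{polarisation} at $n\in\Sigma$ is a real solution of $D=-n\times B$, $B=n\times KD$ with $D\cdot KD=1$. It satisfies $|B|=1$ and $B\cdot D=B\cdot KD=0$. Moreover,
\begin{equation}\label{eq:ng}
 n=D\times B,\qquad g(n):=\nabla\lambda(n)=KD\times B ,
\end{equation}
where the second formula, valid at regular points, is first order perturbation theory. It follows that
\begin{equation}\label{eq:dual}
 B=g\times D,\qquad KD=-g\times B .
\end{equation}
In other words, the group velocity $g(n)$ lies on the slowness surface $\Sigma^\star$ of the crystal $K^{-1}$, called the \emph{wave surface}, and $(KD,B)$ is a polarisation there. Applying \eqref{eq:ng} to that crystal, whose eigenvalue we call $\lambda^\star$, we obtain
\begin{equation}\label{eq:inverse}
 n=\nabla\lambda^\star\bigl(g(n)\bigr)\qquad\text{if $g(n)$ is a regular point of $\Sigma^\star$.}
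\end{equation}

\subsection{The ray axes and genuine non--linearity}

The singular points of $\Sigma^\star$ are the four vectors $v=(v_1,0,v_3)$ with $|v|^2=K_2$ and $K_1v_1^2+K_3v_3^2=K_1K_3$, that is,
\[
 v_1^2=K_3\,\frac{K_1-K_2}{K_1-K_3},\qquad v_3^2=K_1\,\frac{K_2-K_3}{K_1-K_3}.
\]
We call them the \emph{ray axes}. Since $K_1-v_3^2=K_1v_1^2/K_3$ and $K_3-v_1^2=K_3v_3^2/K_1$, the linear energy density seen by an observer of velocity $v$ is
\begin{equation}\label{eq:Kv}
\begin{split}
 \mathcal K_v(D,B)&:=\tfrac12\bigl(D\cdot KD+|B|^2\bigr)-v\cdot(D\times B)\\
 &=\tfrac12|B-v\times D|^2+\frac{(v\cdot KD)^2}{2K_1K_3}.
\end{split}
\end{equation}
This form is non--negative. Its kernel is $\mathcal Z_v=\{(e,v\times e):e\in\Pi_v\}$, where
\[
 \Pi_v=\{e\in\R^3: v\cdot Ke=0\}.
\]
We give $\Pi_v$ the norm $|e|_K=(e\cdot Ke)^{1/2}$.

\begin{lemma}\label{lem:circle}
The set $\mathcal C_v=\{n\in\Sigma:v\cdot n=1\}$ is a circle of regular points. Its polarisations are the elements of $\mathcal Z_v$ with $|e|_K=1$. A neighbourhood $\mathcal U_v$ of it in $\Sigma$ has a smooth parametrisation $n(\omega,\zeta)$, with $\omega$ an angle, such that
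\begin{equation}\label{eq:zeta}
 1-v\cdot n(\omega,\zeta)=\zeta^2 .
\end{equation}
Finally, $\dist(n,\mathcal C_v)\le C|g(n)-v|$ for all regular $n\in\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:ng}, any polarisation at $n$ satisfies $\mathcal K_v(D,B)=1-v\cdot n$. So the polarisations on $\mathcal C_v$ lie in $\mathcal Z_v$. Conversely, let $(e,b)\in\mathcal Z_v$ with $|e|_K=1$, and put $n=e\times b$. Since $\mathcal K_v$ and its gradient vanish at $(e,b)$, we have $Ke=-v\times b$ and $v\cdot n=|b|^2=1$. Hence $-n\times b=e$ and $n\times Ke=b$, so that $n\in\mathcal C_v$.

If $e^\perp$ is the component of $e$ orthogonal to $v$, then $|e^\perp|^2=1/K_2$ and $n=v/K_2-(v\cdot e)e^\perp$. As $Kv$ is not parallel to $v$, the number $v\cdot e$ is a non--zero linear function of $e^\perp$. Thus $n$ runs twice through a circle of positive radius. At a singular point of this circle the eigenspace would be all of $\mathcal Z_v$, and the circle would reduce to a point. So there is none.

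Since $n=D\times B$ is a Lipschitz function of the polarisation,
\[
 \dist(n,\mathcal C_v)^2\le C\dist\bigl((D,B),\mathcal Z_v\bigr)^2\le C\mathcal K_v(D,B)=C(1-v\cdot n).
\]
Thus $1-v\cdot n$ vanishes to exactly second order on the circle, and has a smooth signed square root $\zeta$. By \eqref{eq:dual} and \eqref{eq:Kv} we also have $\mathcal K_v(D,B)\le C|g(n)-v|^2$, which gives the last claim.
\end{proof}

We write $n(\omega)=n(\omega,0)$. We call the crystal \emph{genuinely non--linear} if $\chi(e,e,e)\neq0$ for some ray axis $v$ and some $e\in\Pi_v$.

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $K_1>K_2>K_3>0$ and let $\chi$ be a symmetric trilinear form.
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item\label{it:lower} There are $c,C>0$ such that, for all small $\eps$, every admissible datum $f$ with $\norm f_{(9)}\le\eps$ has a smooth solution of \eqref{eq:maxwell} for $0\le t\le c\,\eps^{-2}\log^2(1/\eps)$. On this interval
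\[
 \norm{u(t)}_{W^{1,\infty}}\le C\eps,\qquad \norm{u(t)-e^{tL}f}_{H^4}\le\eps^{3/2}.
\]
\item\label{it:upper} Assume that the crystal is genuinely non--linear, and let $N\ge9$ and $A>0$. There is $C>0$ such that, for all small $\eps$, there are an admissible datum $f_\eps$ with $\norm{f_\eps}_{(N)}\le\eps$ and a time $t_\sharp\le C\eps^{-2}\log^2(1/\eps)$ for which the solution is smooth on $[0,t_\sharp]$ and
\[
 \norm{u(t)}_{L^\infty}\le C\eps\jap t^{-1/2}\quad(0\le t\le t_\sharp),\qquad \norm{\nabla u(t_\sharp)}_{L^\infty}\ge\eps^{-A}.
\]
\end{enumerate}
\end{theorem}

Let $T_{N,A}(\eps)$ be the supremum of the times up to which all solutions with $\norm{u(0)}_{(N)}\le\eps$ exist and satisfy $|\nabla u|\le\eps^{-A}$. For a genuinely non--linear crystal, every $N\ge9$ and every $A\ge0$, the theorem says that
\[
 c\,\eps^{-2}\log^2(1/\eps)\le T_{N,A}(\eps)\le C_{N,A}\,\eps^{-2}\log^2(1/\eps).
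\]

\begin{remark*}
The data in \eqref{it:upper} have the form $f_\eps=\eps f+\mathcal O(\eps^{N-1})$ in $\norm\cdot_{(N)}$, with $f$ independent of $\eps$. The small correction cannot be omitted. By Lemma~\ref{lem:smooth} below, the solution with datum exactly $\eps f$ stays close to the linear one up to any fixed multiple of $\eps^{-2}\log^2(1/\eps)$.
\end{remark*}

\subsection{Some notation}

Throughout, $\eps$ is small in terms of all quantities fixed before it. Constants implied by $\lesssim$, $\asymp$ and $\mathcal O$ may depend on those quantities but not on $\eps$. The symbol $o(1)$ refers to $\eps\to0$ and is uniform in the other variables. Thus $a=\eps^{o(1)}$ means that, for every $c>0$, we have $\eps^c\le a\le\eps^{-c}$ for small $\eps$. In $L^qL^r$ the first exponent refers to time. Given a ray axis $v$, we put
\[
 X=x-vt,\qquad \partial_t^v=\partial_t+v\cdot\nabla .
\]

\subsection{A reminder on the energy estimate}

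\begin{lemma}\label{lem:energy}
Let $u$ be a solution with $|D|\le\delta_\star$, let $\partial_t\bar u=L\bar u+\mathcal N(\bar u,\bar u)+R$, and put $w=u-\bar u$. If $I$ is an interval with end points $t_0$ and $t$, then
\[
 \norm{w(t)}_{H^k}\le C_k\Bigl(\norm{w(t_0)}_{H^k}+\int_I\norm R_{H^k}\Bigr)\exp\Bigl(C_k\int_I\bigl(\norm{\bar u}_{W^{k+1,\infty}}+\norm w_{W^{1,\infty}}\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Write $w=(d,b)$. Apart from $R$, we have $\partial_t\partial^\alpha d=\curl\partial^\alpha b$ and $\partial_t\partial^\alpha b=-\curl\bigl((K+\chi(D))\partial^\alpha d\bigr)+F_\alpha$. For $|\alpha|\le k$, the Leibniz rule and the Moser inequality bound $\norm{F_\alpha}_{L^2}$ by $(\norm{\bar u}_{W^{k+1,\infty}}+\norm w_{W^{1,\infty}})\norm w_{H^k}$. Differentiate $\sum_\alpha\int\partial^\alpha d\cdot(K+\chi(D))\partial^\alpha d+|\partial^\alpha b|^2$ and apply the Gronwall lemma.
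\end{proof}

\section{The decay of linear waves and the lower bound on the lifespan}\label{sec:linear}

\subsection{Thin slices of the slowness surface}

For $\Omega\subset\Sigma$, let
\[
 m_\Omega(t,x)=\int_\Omega\jap{n\cdot x-t}^{-2}\,dS(n).
\]
Let $\Sigma_r$ be the set of regular points at distance at least $r$ from all four circles $\mathcal C_v$.

\begin{lemma}\label{lem:slab}
If $\mathcal U_v$ is small enough, then for $t\ge2$ and $1/t\le r\le1$,
\begin{align}
 m_{\mathcal U_v}(t,x)&\lesssim t^{-1/2}\jap X^{-1/2}\log(2+|X|),\label{eq:near}\\
 m_{\Sigma_r}(t,x)&\lesssim (rt)^{-1}\log t .\label{eq:far}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:zeta}, $F:=n\cdot x-t=n(\omega,\zeta)\cdot X-t\zeta^2$. Suppose first that $|X|\le ct$, with $c$ small. Then $\partial_\zeta^2F\asymp-t$, and $F$ has one critical point in $\zeta$. The critical value $F_0(\omega)$ equals $n(\omega)\cdot X+\mathcal O(c|X|)$ in $C^3$, and
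\[
 \int\jap F^{-2}d\zeta\lesssim t^{-1/2}\jap{F_0(\omega)}^{-1/2}.
\]
The vectors $n,n',n''$ are independent, since the plane of the circle misses the origin. Hence $|F_0|+|F_0'|+|F_0''|\gtrsim|X|$, and the set $\{|F_0|\le h\}$ has measure $\lesssim(h/|X|)^{1/2}$. Summing over dyadic $h$ gives \eqref{eq:near}. Next let $|X|\ge ct$, and shrink $\mathcal U_v$ so that $|\zeta|$ is small compared with $c$. Since $n,\partial_\omega n,\partial_\zeta n$ are independent, $|F|+|\partial_\omega F|+|\partial_\zeta F|\gtrsim|X|$, while $\norm F_{C^2}\lesssim|X|$. Thus $m_{\mathcal U_v}\lesssim1/|X|$, which again gives \eqref{eq:near}.

For \eqref{eq:far} we may assume $|x|\gtrsim t$, since otherwise $m_\Sigma\lesssim t^{-2}$. Put $l(n)=n\cdot x/|x|$. It suffices to bound by $(rt)^{-1}\log t$ the area of $\{n\in\Sigma_r:l(n)\in I\}$ for any interval $I$ of length $1/t$. By Lemma~\ref{lem:circle}, $g(\Sigma_r)$ stays at distance $\gtrsim r$ from the singular points of $\Sigma^\star$. By \eqref{eq:inverse}, and \eqref{eq:hess} for $\Sigma^\star$, the map $g$ is injective on $\Sigma_r$ and the differential of its inverse is $\mathcal O(1/r)$.

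The tangential gradient $|\nabla_\Sigma l|$ is the sine of the angle between $g(n)$ and $x$. So $g$ maps the set $\{|\nabla_\Sigma l|\le h\}\cap\Sigma_r$ into four balls of radius $\mathcal O(h)$. For $h=1/t$ this set therefore has area $\lesssim(rt)^{-2}$. For general $h$, the image of its intersection with a level set of $l$ is a semi--algebraic curve of bounded complexity inside those balls. By the Crofton formula this curve has length $\lesssim h$, so the intersection itself has length $\lesssim h/r$. By the coarea formula, the part of $\{l\in I\}\cap\Sigma_r$ on which $h/2\le|\nabla_\Sigma l|\le h$ has area $\lesssim(rt)^{-1}$. There are $\mathcal O(\log t)$ dyadic values of $h$ to be summed.
\end{proof}

\subsection{The decay estimates}

The rate $t^{-1/2}$ below is that of Liess \cite{Lie91}. Interpolating it with $L^2$ would give only $t^{-1/4}$ in $L^4$, and we shall need an exponent larger than $3/8$.

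\begin{lemma}\label{lem:decay}
For admissible $f$,
\begin{gather}
 \norm{e^{tL}f}_{L^\infty}\lesssim\jap t^{-1/2}\norm f_{(4)},\qquad \norm{e^{tL}f}_{L^4}\lesssim\jap t^{-2/5}\norm f_{(4)},\label{eq:decay}\\
 \norm{e^{tL}f}_{L^4L^\infty}\lesssim\norm f_{H^2}.\label{eq:strichartz}
\end{gather}
\end{lemma}

\begin{proof}
Let $\norm f_{(4)}=1$, so that $|\partial^\alpha\hat f|\lesssim\jap\xi^{-4}$ for $|\alpha|\le2$. With $\mathbb P(n)$ the eigenprojection at $n$, we have $e^{tL}f=2\re u_\Sigma$, where
\[
 u_\Omega(t,x)=\frac1{(2\pi)^3}\int_\Omega\int_0^\infty e^{i\rho(n\cdot x-t)}\,\mathbb P(n)\hat f(\rho n)\,\rho^2d\rho\,\frac{dS(n)}{|g(n)|}.
\]
Two integrations by parts in $\rho$, and the Plancherel theorem, give
\begin{equation}\label{eq:pieces}
 |u_\Omega|\lesssim m_\Omega,\qquad \norm{u_\Omega(t)}_{L^2}^2\lesssim\operatorname{area}(\Omega).
\end{equation}
The $L^\infty$ bound now follows from Lemma~\ref{lem:slab}.

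For the $L^4$ bound let $t$ be large. If $\Omega$ is the set at distance $\asymp r\ge t^{-1/3}$ from the circles, then \eqref{eq:far} and \eqref{eq:pieces} give $\int|u_\Omega|^4\lesssim r(rt)^{-2}\log^2t\le t^{-5/3}\log^2t$. If $\Omega$ is the $t^{-1/3}$--neighbourhood of $\mathcal C_v$, we use \eqref{eq:near} on all four factors where $|X|\le t^{1/3}$, and on two of them elsewhere. This gives
\[
 \int|u_\Omega|^4\lesssim\bigl(t^{-2}\,t^{1/3}+t^{-1}\,t^{-1/3}\,t^{-1/3}\bigr)\log^4t\lesssim t^{-5/3}\log^4t .
\]
There are $\mathcal O(\log t)$ pieces, and $5/12>2/5$, so \eqref{eq:decay} follows.

The same argument bounds by $C|t|^{-1/2}$ the kernel of $e^{tL}\jap\nabla^{-4}$ composed with the orthogonal projection onto divergence--free fields. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality then give \eqref{eq:strichartz}.
\end{proof}

Put $\mathcal B(u,u')(t)=\int_0^te^{(t-t')L}\mathcal N(u,u')(t')\,dt'$. As $\mathcal N(u,u')$ is divergence--free, \eqref{eq:strichartz} implies, on any interval $[0,T]$,
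\begin{equation}\label{eq:duhamel}
 \norm{\mathcal B(u,u')}_{L^\infty H^k}+\norm{\mathcal B(u,u')}_{L^4W^{k,\infty}}\lesssim\norm{u\otimes u'}_{L^1H^{k+3}}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}~(\ref{it:lower})}

Let $T=c\,\eps^{-2}\log^2(1/\eps)$, $u_1=e^{tL}f$ and $w=u-u_1$. By \eqref{eq:decay}, on $[0,T]$,
\[
 \norm{u_1}_{L^1W^{5,\infty}}\lesssim\sqrt c\,\log(1/\eps),\qquad\norm{u_1\otimes u_1}_{L^1H^5}\lesssim\eps^2T^{1/5}=\eps^{8/5-o(1)}.
\]
Consider an initial subinterval on which $|D|\le\delta_\star$ and $\norm w_{L^1W^{1,\infty}}\le1$. If $c$ is small, Lemma~\ref{lem:energy} gives $\norm w_{L^\infty H^4}\le\eps^{31/20}$ there. Since $w=\mathcal B(u_1,u_1)+2\mathcal B(u_1,w)+\mathcal B(w,w)$, we obtain from \eqref{eq:duhamel}
\[
 \norm w_{L^4W^{1,\infty}}\lesssim\eps^{8/5-o(1)}+\bigl(\norm{u_1}_{L^1W^{4,\infty}}+\norm w_{L^1L^\infty}\bigr)\norm w_{L^\infty H^4}\le\eps^{31/20-o(1)}.
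\]
Hence $\norm w_{L^1W^{1,\infty}}\le T^{3/4}\eps^{31/20-o(1)}=\eps^{1/20-o(1)}$, and $\norm u_{W^{1,\infty}}\lesssim\eps$. Both assumptions are improved, so the solution reaches $T$ with the stated bounds. \qed

\section{The background wave}\label{sec:background}

From now on $T_2$ denotes a time with $T_2\asymp\eps^{-2}\log^2(1/\eps)$. The implied constants are arbitrary but fixed.

\subsection{Solutions with a fixed profile}

\begin{lemma}\label{lem:smooth}
Let $f$ be admissible and independent of $\eps$. The solution $\bar u$ with datum $\eps f$ exists on $[0,T_2]$, and $\tilde u=\bar u-\eps e^{tL}f$ satisfies, for all $\alpha$,
\[
 |\partial^\alpha\tilde u(t,x)|\le\eps^{8/5-o(1)}\jap t^{-1/4}.
\]
For $t\ge1$ and $X$ in a fixed bounded set, the same bound holds for every $(t\partial_t^v)^i\partial^\alpha\tilde u$.
\end{lemma}

\begin{proof}
Put $u_1=\eps e^{tL}f$ and $u_j=\sum_{a+b=j}\mathcal B(u_a,u_b)$ for $j\ge2$. Let $S=t\partial_t+x\cdot\nabla$, and on $[0,T_2]$ let
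\[
 [u]_k=\sum_{i+|\alpha|\le k}\bigl(\norm{S^i\partial^\alpha u}_{L^\infty L^2}+\norm{S^i\partial^\alpha u}_{L^4L^\infty}\bigr).
\]
This also controls the norms in $L^8L^4$. By dilation invariance, $S^iu_1=\eps e^{tL}(x\cdot\nabla)^if$ and $S\mathcal B(u,u')=\mathcal B(Su,u')+\mathcal B(u,Su')$. So \eqref{eq:decay}, \eqref{eq:duhamel} and the H\"older inequality give
\begin{gather*}
 [\mathcal B(u_1,u_1)]_k\lesssim\eps^2T_2^{1/5},\qquad[\mathcal B(u_1,u)]_k\lesssim\eps T_2^{7/8-2/5}[u]_{k+3},\\
 [\mathcal B(u,u')]_k\lesssim T_2^{3/4}[u]_{k+3}[u']_{k+3}.
\end{gather*}
Since $\eps T_2^{7/8-2/5}=\eps^{1/20-o(1)}$, induction yields $[u_j]_k\le\eps^{3/2+j/20-o(1)}$ for all $j\ge2$ and all $k$. The Sobolev inequality for $r\mapsto U(rt,rx)$ on $[\frac12,1]$ shows that
\[
 |U(t,x)|\lesssim t^{-1/4}\bigl(\norm U_{L^4L^\infty}+\norm{SU}_{L^4L^\infty}\bigr).
\]
As $t\partial_t^v=S-X\cdot\nabla$, every $u_j$ with $j\ge2$ therefore obeys the bounds claimed for $\tilde u$. For $t\le1$ we use the embedding of $H^2$ instead.

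The sum $u_1+\dots+u_J$ solves the equation with the error $R=-\sum\mathcal N(u_a,u_b)$, summed over $a,b\le J<a+b$. The equations for the $u_j$ give $\norm{\partial_t^iu_j}_{H^k}\lesssim\eps^{j/20}$ by induction, so $\norm{\partial_t^iR}_{H^k}\lesssim\eps^{J/20}$. The norm of $u_1+\dots+u_J$ in $L^1W^{k+1,\infty}$ is at most $C_k\log(1/\eps)$, with $C_k$ independent of $J$. For large $J$, Lemma~\ref{lem:energy} and a continuity argument now show that $\bar u$ exists on $[0,T_2]$ and differs from the sum by $\mathcal O(\eps^{J/20-C_k'})$ in $H^k$. By the equation, the same is true of the time derivatives. Since $J$ is arbitrary, the lemma follows.
\end{proof}

In particular $\norm{\bar u(t)}_{W^{k,\infty}}\lesssim\eps\jap t^{-1/2}$ on $[0,T_2]$, for every $k$.

\subsection{The choice of the profile}

Assume from now on that the crystal is genuinely non--linear, and fix a ray axis $v$ with $\chi|_{\Pi_v}\ne0$. Let $e_0$ maximise $\chi(e,e,e)$ on the unit circle of $\Pi_v$, and put
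\[
 \kappa=\tfrac12\chi(e_0,e_0,e_0)>0,\qquad b_0=v\times e_0,\qquad n_0=e_0\times b_0=n(\omega_0).
\]
By a theorem of Banach \cite{Ban}, a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. Thus
\begin{equation}\label{eq:banach}
 |\chi(e,e',e')|\le2\kappa\,|e|_K|e'|_K^2,\qquad e,e'\in\Pi_v .
\end{equation}
For $\omega$ in a small arc $I$ around $\omega_0$, choose a smooth polarisation $r(\omega,\zeta)$ at $n(\omega,\zeta)$. Write $r(\omega,0)=(e(\omega),v\times e(\omega))$, with $e(\omega_0)=e_0$. Fix $\omega_1\in I\setminus\{\omega_0\}$ so close to $\omega_0$ that $e_1=e(\omega_1)$ satisfies $\chi(e_1,e_0,e_0)>0$, and put $n_1=n(\omega_1)$.

We use the following amplitude and slow time:
\[
 \delta=\eps t^{-1/2},\qquad\tau=2\eps t^{1/2},\qquad d\tau=\delta\,dt .
\]
Let $T_1$ be the time at which $\tau$ equals $\tau_1=\log^{1/2}(1/\eps)$, and let $\tau_2\asymp\log(1/\eps)$ be its value at $T_2$. Put
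\[
 \Lambda(t)=e^{\kappa(\tau-\tau_1)} .
\]

\begin{lemma}\label{lem:profile}
For each $\eta\in(0,1)$ there are an admissible $f$, a number $\gamma_1>0$ and a smooth map $\Phi:\R^3\to\Pi_v$ such that
\begin{equation}\label{eq:Phi}
 |v\cdot\nabla\Phi|_K\le1+\eta,\qquad\Phi(X)=-(n_0\cdot X)e_0+\tfrac12\gamma_1(n_1\cdot X)^2e_1+\mathcal O(|X|^3),
\end{equation}
and such that the solution $\bar u=(\bar D,\bar B)$ with datum $\eps f$ satisfies, on $[T_1,T_2]$,
\begin{align}
 \bar D/\delta&=\Phi(X)+\mathcal O(\eps^{1/11})&&\text{for $X$ in any bounded set,}\label{eq:local}\\
 |\nabla_{t,x}\bar u|/\delta&\lesssim\jap X^{-1/3}+\eps^{1/11}&&\text{for all $X$.}\label{eq:global}
\end{align}
Any number of derivatives $t\partial_t^v$ and $\nabla$ may be applied to \eqref{eq:local}.
\end{lemma}

\begin{proof}
Let $a\in C_c^\infty((0,\infty)\times I)$, and let $\mathfrak c$ be a cut--off of small support which equals $1$ near $0$. Define an admissible $f$ by
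\[
 e^{tL}f=\re\iiint e^{i\rho(n(\omega,\zeta)\cdot X-t\zeta^2)}\,e^{i\pi/4}(\rho/\pi)^{1/2}a(\rho,\omega)\,\mathfrak c(\zeta)\,r(\omega,\zeta)\,d\rho\,d\omega\,d\zeta .
\]
By stationary phase in $\zeta$, the first component is $t^{-1/2}(\Phi(X)+\mathcal O(1/t))$ for bounded $X$, with all the derivatives mentioned above. Here
\[
 \Phi(X)=\int_I\mathfrak f\bigl(n(\omega)\cdot X,\omega\bigr)e(\omega)\,d\omega,\qquad\mathfrak f(h,\omega)=\re\int_0^\infty e^{i\rho h}a(\rho,\omega)\,d\rho .
\]
Since $\eps^{8/5}t^{-1/4}/\delta\le\eps^{1/10-o(1)}$, Lemma~\ref{lem:smooth} gives \eqref{eq:local}. Together with \eqref{eq:near} and \eqref{eq:pieces}, it gives \eqref{eq:global}.

It remains to choose $a$. As $v\cdot n(\omega)=1$, we have $|v\cdot\nabla\Phi|_K\le\norm{\mathfrak f}$, where $\norm{\mathfrak f}=\int\sup_h|\partial_h\mathfrak f|\,d\omega$. Take $a_0,a_1\in C_c^\infty(0,\infty)$ with $a_0\ge0$, $\int a_0=1$, $\int a_1=0$ and $\int\rho^2a_1=-1$, and put
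\[
 \mathfrak f_0(h)=-\int\rho^{-1}\sin(\rho h)\,a_0\,d\rho,\qquad\mathfrak f_1(h)=\int\cos(\rho h)\,a_1\,d\rho .
\]
Then $|\mathfrak f_0'|\le1$, and $\mathfrak f_0(n_0\cdot X)e_0+\gamma_1\mathfrak f_1(n_1\cdot X)e_1$ has the $2$--jet required in \eqref{eq:Phi}. Fix $\gamma_1>0$ with $\gamma_1\sup|\mathfrak f_1'|\le\eta/2$. Mollifying the point masses at $\omega_0$ and $\omega_1$, we obtain functions $\mathfrak f$ of the allowed form, with $\norm{\mathfrak f}\le1+\eta/2$, for which the $2$--jet of $\Phi$ at $0$ tends to the required one. The jets of all allowed $\Phi$ form a finite--dimensional space, which therefore contains the required jet. Fix finitely many allowed functions whose jets span this space. Adding a small linear combination of them makes the jet exact and keeps $\norm{\mathfrak f}\le1+\eta$.
\end{proof}

\subsection{The growth of perturbations}

Let $\bar u$ be as in Lemma~\ref{lem:profile}, and put $\bar K=K+\chi(\bar D)$. If $u$ is another solution, then $w=u-\bar u=(d,b)$ is divergence--free and satisfies
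\begin{equation}\label{eq:diff}
 \partial_td=\curl b,\qquad\partial_tb=-\curl\bigl(\bar Kd+\tfrac12\chi(d,d)\bigr).
\end{equation}
The next estimate requires no bound on $\nabla w$.

\begin{lemma}\label{lem:growth}
If $|w|\le\eps^3$ on $[T_1,t]\times\R^3$, where $t\le T_2$, then
\[
 \norm{w(t)}_{L^2}^2\lesssim\Lambda(t)^{1+3\eta}\,\norm{w(T_1)}_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let $\varrho>0$ be small, let $V=(1-\varrho)v$, and put
\[
 \mathcal F=\int\tfrac12d\cdot\bar Kd+\tfrac16\chi(d,d,d)+\tfrac12|b|^2-V\cdot(d\times b)\,dx .
\]
By \eqref{eq:diff}, the first three terms have the time derivative $\frac12\int\chi(\partial_t\bar D,d,d)$. Put $e=\bar Kd+\frac12\chi(d,d)$. Using $\dv d=\dv b=0$, we find
\[
 \frac d{dt}\int V\cdot(d\times b)=-\int V\cdot(d\times\curl e)=\int e\cdot(V\cdot\nabla)d=-\frac12\int\chi(V\cdot\nabla\bar D,d,d).
\]
Therefore
\begin{equation}\label{eq:dF}
 \frac{d\mathcal F}{dt}=\frac12\int\chi\bigl(\partial_t^v\bar D-\varrho\,v\cdot\nabla\bar D,\,d,\,d\bigr)\,dx .
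\end{equation}
Put $\mathcal K_0=\frac12(d\cdot Kd+|b|^2)$. The integrand of $\mathcal F$ is $\varrho\mathcal K_0+(1-\varrho)\mathcal K_v+o(1)|w|^2$. Hence $\mathcal F\asymp\norm w_{L^2}^2$.

If $w\in\mathcal Z_v$, then $\mathcal K_0=|d|_K^2$, so \eqref{eq:banach} and \eqref{eq:Phi} give $\frac12|\chi(v\cdot\nabla\Phi,d,d)|\le\kappa(1+\eta)\mathcal K_0$. Since $\mathcal K_v\asymp\dist(w,\mathcal Z_v)^2$, it follows for all $w$ that
\[
 \tfrac12|\chi(v\cdot\nabla\Phi,d,d)|\le\kappa(1+2\eta)\mathcal K_0+C_\eta\mathcal K_v .
\]
Fix $\varrho$ so that $\varrho C_\eta\le\kappa(1-\varrho)$. In \eqref{eq:dF} we use \eqref{eq:local} for $|X|\le R$, where it also gives $\partial_t^v\bar D=o(\delta)$, and \eqref{eq:global} for $|X|\ge R$. The result is
\[
 \frac{d\mathcal F}{d\tau}\le\kappa(1+2\eta)\mathcal F+\bigl(CR^{-1/3}+o(1)\bigr)\norm w_{L^2}^2 .
\]
For large fixed $R$ the right--hand side is at most $\kappa(1+3\eta)\mathcal F$.
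\end{proof}

\section{The trapped rays}\label{sec:rays}

We call a quantity \emph{tame} if it is $\mathcal O(\eps^{-C})$, where the exponent $C$ depends only on the number of derivatives involved. In particular $C$ does not depend on $\eta$, on $f$ or on the constants in $T_2$, although the implied constant may.

\subsection{The evolution equations for the rays}

For $\xi$ near $n_0$, let $\lambda(\bar K,\xi)$ be the simple eigenvalue which continues $\lambda(\xi)$ when $K$ is replaced by $\bar K$. In the coordinates $(t,X)$, the rays of the background are generated by the Hamiltonian
\[
 H(t,X,\xi)=\lambda(\bar K,\xi)-v\cdot\xi .
\]
By \eqref{eq:zeta}, $\lambda(\xi)-v\cdot\xi=\lambda(\xi)\zeta^2$, where $\zeta$ is evaluated at $\xi/\lambda(\xi)$. Use the basis $n_0,\ n'(\omega_0),\ cn_1$ of covectors. Denote the components of $\xi$ by $\xi_j$, the dual basis by $E_j$, and the components of $X$ by $X^j$. Thus $X^1=n_0\cdot X$ and $X^3=cn_1\cdot X$. Put
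\[
 p=\xi_2/\xi_1,\qquad q=(\lambda(\xi)/\xi_1)^{1/2}\zeta ,
\]
and choose $c\neq0$ so that $q=\xi_3/\xi_1$ to first order at $n_0$. The homogeneous change of variables $\xi\mapsto(\xi_1,\xi_1p,\xi_1q)$ extends to a canonical transformation whose position variables $(\theta,s,y)$ are linear in $X$. They satisfy $\xi_1(\theta+ps+qy)=\xi\cdot X$, and
\[
 (s,y)=(X^2,X^3)+\mathcal O\bigl((|p|+|q|)|X|\bigr),\qquad\theta=X^1+\mathcal O\bigl((p^2+q^2)|X|\bigr).
\]

If $(e,b)$ is the polarisation at $\xi/\lambda(\xi)$, the first variation of $\lambda$ in the direction $\chi(\bar D)$ is $\frac12\lambda\chi(\bar D,e,e)$. So \eqref{eq:Phi} and \eqref{eq:local} give, near the origin,
\begin{equation}\label{eq:G}
 H=\xi_1\bigl(q^2+\delta\,G(\tau,\theta,s,y,p,q)\bigr),\qquad G=G^0+\mathcal O(\eps^{1/11}),
\end{equation}
with all derivatives. Here $G^0$ is independent of $\tau$ and $\eps$, and
\begin{equation}\label{eq:G0}
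 G^0=-\kappa\theta+\beta_1\theta p+\beta_2\theta q+\tfrac12\gamma y^2+\text{terms of third order},
\end{equation}
with constants $\beta_1,\beta_2$ and $\gamma>0$. The term $-\kappa\theta$ raises the frequency, and the term $\frac12\gamma y^2$ traps the rays.

Put $\nu=\delta^{1/2}$ and $q=\nu Q$. A prime now denotes $d/d\tau$, so that $\nu'=-\nu/(2\tau)$. Hamilton's equations become $\xi_1'=-G_\theta\xi_1$ and the following system for $Y=(\theta,s,p,y,Q)$:
\begin{equation}\label{eq:rays}
\begin{gathered}
 \theta'=G-pG_p-\nu QG_q-Q^2,\qquad s'=G_p,\qquad p'=-G_s+pG_\theta,\\
 y'=\frac{2Q}\nu+G_q,\qquad Q'=-\frac{G_y}\nu+QG_\theta+\frac Q{2\tau}.
\end{gathered}
\end{equation}

\subsection{The bounds on the rays and their variations}

We denote variations by a dot, and write the linearisation of \eqref{eq:rays} as $\dot Y'=\mathcal M\dot Y$.

\begin{lemma}\label{lem:variation}
Along a solution with $|Y|+|Y'|\le\eps^{1/22}$ there is a matrix $\mathcal P(\tau)$, bounded together with its inverse, such that $W=\mathcal P\dot Y=(W_0,W_\perp)\in\R\times\R^4$ satisfies
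\begin{equation}\label{eq:W}
 W'=\bigl(\diag(0,\mathcal D)+o(1)\bigr)W,\qquad\mathcal D+\mathcal D^T\le-\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Along the solution, the first and second derivatives of $G$ differ by $o(1)$ from those of $G^0$ at the origin, and their total $\tau$--derivatives are $o(1)$. Also $1/\tau=o(1)$. Put
\[
 \dot y_*=\dot y+(G_{y\theta}\dot\theta+G_{ys}\dot s+G_{yp}\dot p)/G_{yy}.
\]
By \eqref{eq:G0} we have, up to terms $o(1)|\dot Y|$,
\begin{gather*}
 \dot\theta'=-\kappa\dot\theta,\qquad\dot s'=\beta_1\dot\theta,\qquad\dot p'=-\kappa\dot p,\\
 \dot y_*'=2\dot Q/\nu+\beta_2\dot\theta,\qquad\dot Q'=-G_{yy}\dot y_*/\nu-\kappa\dot Q .
\end{gather*}
The terms with the large factor $1/\nu$ are exact. Define $W_0=\dot s+\beta_1\dot\theta/\kappa$ and
\[
 W_1=\dot\theta,\quad W_2=\dot p,\quad W_3=(G_{yy}/2)^{1/2}\dot y_*,\quad W_4=\dot Q+\nu\bigl(\tfrac12\beta_2\dot\theta+\tfrac14\kappa\dot y_*\bigr).
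\]
With $\Omega=(2G_{yy})^{1/2}/\nu$ we obtain, to the same accuracy, $W_0'=0$, $W_1'=-\kappa W_1$, $W_2'=-\kappa W_2$, $W_3'=\Omega W_4-\frac\kappa2W_3$ and $W_4'=-\Omega W_3-\frac\kappa2W_4$.
\end{proof}

Since $\tau_2\lesssim\log(1/\eps)$, the forward propagator of \eqref{eq:W} is at most $\eps^{-o(1)}$.

For $|\sigma|\le\eps^{1/11}$, let $Y(\tau,\sigma)$ be the solution of \eqref{eq:rays} which at $\tau_1$ satisfies
\begin{equation}\label{eq:start}
 \theta=p=Q=0,\qquad s=\sigma,\qquad G_y=0 .
\end{equation}
The last condition determines $y=\mathcal O(\eps^{1/11})$, because $\gamma>0$.

\begin{lemma}\label{lem:trapped}
These solutions exist on $[\tau_1,\tau_2]$ and satisfy $|Y|+|Y'|\le\eps^{1/22}$. All their derivatives in $(t,\sigma)$ are tame. The variation $W^\sigma=\mathcal P\partial_\sigma Y$ satisfies
\begin{equation}\label{eq:tangent}
 W^\sigma_0=\eps^{o(1)},\qquad W^\sigma_\perp=o(1)W^\sigma_0 .
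\end{equation}
For any variation $W$, the reduced variation $\widehat W=W_\perp-W_0W^\sigma_\perp/W^\sigma_0$ satisfies
\begin{equation}\label{eq:reduced}
 |\widehat W(t)|\le\eps^{-o(1)}\bigl(\Lambda(t)/\Lambda(t_0)\bigr)^{-1/2}|\widehat W(t_0)|,\qquad t\ge t_0 .
\end{equation}
\end{lemma}

\begin{proof}
At $\tau_1$ we have $|Y|+|Y'|\lesssim\eps^{1/11}$. Assume $|Y|+|Y'|\le\eps^{1/22}$ on an initial interval. By \eqref{eq:rays}, both $Q/\nu$ and $G_y/\nu$ are $\mathcal O(|Y|+|Y'|+\eps^{1/11})$. Differentiating \eqref{eq:rays} in $\tau$ therefore gives
\[
 Y''=\mathcal MY'-\nu^{-1}G_{y\tau}\,\mathbf e_Q+\mathcal O(\eps^{1/11})+o(1)(|Y|+|Y'|),
\]
where $\mathbf e_y,\mathbf e_Q$ denote coordinate vectors. Now $\mathcal M\mathbf e_y=-\nu^{-1}G_{yy}\mathbf e_Q+\mathcal O(1)$. By \eqref{eq:G}, the function $G_{y\tau}/G_{yy}$ and its total derivative are $\mathcal O(\eps^{1/11})$. Hence $U=Y'+(G_{y\tau}/G_{yy})\mathbf e_y$ satisfies
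\[
 U'=\mathcal MU+\mathcal O(\eps^{1/11})+o(1)(|Y|+|U|).
\]
By Lemma~\ref{lem:variation} there is a positive number $o_1=o(1)$ such that
\[
 |\mathcal PU|'\le o_1(|\mathcal PU|+|Y|)+C\eps^{1/11},\qquad|Y|'\le C|\mathcal PU|+C\eps^{1/11}.
\]
We may take $o_1\ge1/\tau_1$. The Gronwall lemma for $|\mathcal PU|+o_1^{1/2}|Y|$ gives $|Y|+|Y'|\le\eps^{1/11-o(1)}$, which improves the assumption.

Each $\partial_\sigma^jY$ solves the linearised equation with a source which is a polynomial, with coefficients $\mathcal O(1/\nu)$, in the lower derivatives. So it is tame by induction. The time derivatives are then tame by \eqref{eq:rays}.

By \eqref{eq:start}, $W^\sigma=(1,0)$ at $\tau_1$. The ratio $m=W^\sigma_\perp/W^\sigma_0$ obeys $|m|'\le-\frac\kappa2|m|+o(1)(1+|m|)^2$. Thus $m=o(1)$ and $(W_0^\sigma)'=o(1)W_0^\sigma$, which proves \eqref{eq:tangent}. Finally, $W-(0,\widehat W)$ is a multiple of $W^\sigma$, so \eqref{eq:W} gives $\widehat W'=(\mathcal D+o(1))\widehat W$. This proves \eqref{eq:reduced}.
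\end{proof}

\subsection{Coordinates adapted to the rays}

Let $X(t,\sigma)$ and $\xi(t,\sigma)$ be the position and covector of these rays, with $\xi_1=1$ at $T_1$. The gain in frequency on the central ray is
\begin{equation}\label{eq:mu}
 \mu(t):=\xi_1(t,0)=\exp\Bigl(-\int_{\tau_1}^\tau G_\theta\Bigr)=\eps^{o(1)}\Lambda(t).
\end{equation}
We have $\xi\cdot\partial_\sigma X=0$ at $T_1$ by \eqref{eq:start}, and a homogeneous Hamiltonian flow preserves this. Introduce coordinates $(\vartheta,\sigma,z)$ by
\[
 X=X(t,\sigma)+\vartheta E_1+z\Bigl(E_3-\frac{\xi_3}{\xi_1}(t,\sigma)E_1\Bigr).
\]
By \eqref{eq:tangent}, $\partial_\sigma X(t,\sigma)=W_0^\sigma(E_2+o(1))$. So the Jacobian $j(t)$ at the origin has size $\eps^{o(1)}$. On a ball of radius $\eps^C$ the map is therefore a diffeomorphism, and its derivatives and those of its inverse are tame. At $\vartheta=z=0$ we have $\xi=\xi_1d\vartheta$ and $dz=dX^3+o(1)$.

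Let $\widetilde H(t,\vartheta,\sigma,z,\tilde\xi)$ be the Hamiltonian in the new coordinates. It includes the term, linear in $\tilde\xi$, which comes from their dependence on time. The curves $\vartheta=z=0$, $\sigma=\text{const.}$, with $\tilde\xi$ parallel to $(1,0,0)$, are rays. Therefore
\begin{equation}\label{eq:rest}
 \nabla_{\tilde\xi}\widetilde H=0,\qquad\widetilde H=\partial_\sigma\widetilde H=\partial_z\widetilde H=0\qquad\text{at }\vartheta=z=0,\ \tilde\xi=(1,0,0),
\end{equation}
for every $\sigma$. Put $h(t,\vartheta,\sigma,z,\varpi)=\widetilde H(t,\vartheta,\sigma,z,(1,0,\varpi))$. In the rest of this section its derivatives are evaluated on the central ray. There $d\mu/dt=-h_\vartheta\mu$. Also $h_{\varpi\varpi}=\nabla_\xi^2H(dz,dz)=2+o(1)$.

\begin{lemma}\label{lem:riccati}
There is an absolute constant $C_0$ such that, for each $\varsigma\in(0,1]$, the equation
\begin{equation}\label{eq:riccati}
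 \frac{dM}{dt}-h_\vartheta M+h_{zz}+2h_{z\varpi}M+h_{\varpi\varpi}M^2=0
\end{equation}
has a solution on $[T_1,T_2]$ with $\im M>0$ and
\[
 \im M(T_2)=\frac1\varsigma,\qquad|M|+\frac1{\im M}\le\frac{\eps^{-C_0}}\varsigma,\qquad\int_{T_1}^{T_2}(\im M)^{1/4}dt\le\eps^{-C_0}\varsigma^{1/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rest}, the variations of the central ray which leave $\vartheta$ and $\tilde\xi_2/\tilde\xi_1$ equal to zero form an invariant subspace. On it, with $\varpi=\tilde\xi_3/\tilde\xi_1$,
\[
 \frac{d\dot z}{dt}=h_{z\varpi}\dot z+h_{\varpi\varpi}\dot\varpi,\qquad\frac{d\dot\varpi}{dt}=-h_{zz}\dot z+(h_\vartheta-h_{z\varpi})\dot\varpi .
\]
Thus $(Z,P)=\mu^{1/2}(\dot z,\dot\varpi)$ solves a real trace--free system with tame coefficients, and $M=P/Z$ solves \eqref{eq:riccati}. The quantities $\dot z$ and $\dot\varpi$ are tame linear functions of $\dot Y$ which vanish on $\partial_\sigma Y$, hence tame linear functions of $\widehat W$. Conversely, any values of them are attained by a variation in the subspace whose size is larger by at most a tame factor. By \eqref{eq:reduced} and \eqref{eq:mu}, the forward propagator for $(Z,P)$ is tame. Its determinant is $1$, so the backward propagator is tame as well.

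Let $(Z_1,P_1)$ and $(Z_2,P_2)$ be the solutions with values $(0,1)$ and $(1,0)$ at $T_2$. Take $(Z,P)=(Z_1,P_1)-i\varsigma(Z_2,P_2)$. Then $\im(\bar ZP)=\varsigma$ at all times. Hence $\im M=\varsigma/|Z|^2$ and $|M|\le|P|^2/\varsigma$, which gives the first two claims.

For the third it suffices to show that $\int|Z_1|^{-1/2}dt$ is tame. We have $|Z_1|+|P_1|\ge\eps^C$ and $h_{\varpi\varpi}\ge1$, so that $|Z_1|+|dZ_1/dt|\ge\eps^{C'}$. Since $d^2Z_1/dt^2$ is tame, $[T_1,T_2]$ splits into a tame number of intervals on each of which $|Z_1|$ or $|dZ_1/dt|$ is at least $\eps^{C'}/4$. On each of them the integral is tame.
\end{proof}

For small $\varsigma$, the final value $\varsigma^{-1/4}$ of $(\im M)^{1/4}$ is large, while its integral is small. This will allow the gradient to become large before the non--linear terms have any effect.

\section{The growth of the gradient}\label{sec:gradient}

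\subsection{The choice of the parameters}

Let $N\ge9$ and $A>0$ be given. Put
\begin{equation}\label{eq:parameters}
 \varsigma=\eps^{4(A+C_0+2)},\qquad k_0=\eps^{-m_0},\qquad\ell=k_0^{-1/4},\qquad b_*=\eps^{3N}k_0^{-N-1}.
\end{equation}
In this section the exponents $C$ in factors $\eps^{-C}$ depend only on $N$ and $A$. We take $m_0=m_0(N,A)$ large compared with all of them. Define $\Lambda_2=\eps^{-m_1}$ by
\begin{equation}\label{eq:Lambda2}
 b_*\,k_0^{15/8}\Lambda_2^{9/4}=1 .
\end{equation}
Then $m_1>1$ depends only on $N$ and $A$. Define $T_2$ by $\Lambda(T_2)=\Lambda_2$, so that $T_2\asymp\eps^{-2}\log^2(1/\eps)$. Finally, let $\eta=1/(3m_1)$, so that $\Lambda_2^{3\eta}=1/\eps$. Take $f$ and $\bar u$ from Lemma~\ref{lem:profile}, and $M$ from Lemma~\ref{lem:riccati}. There is no circularity, since tame exponents do not depend on $\eta$ or $T_2$.

\subsection{A beam for the adjoint equation}

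For $\psi=(\psi_E,\psi_H)$, let
\[
 \mathcal L\psi=\bigl(\partial_t\psi_E-\bar K\curl\psi_H,\ \partial_t\psi_H+\curl\psi_E\bigr).
\]
If $\psi$ has compact support in space and $w$ solves \eqref{eq:diff}, then
\begin{equation}\label{eq:pairing}
 \frac d{dt}\int w\cdot\psi\,dx=\int w\cdot\mathcal L\psi\,dx-\frac12\int\chi(d,d,\curl\psi_H)\,dx .
\end{equation}

\begin{lemma}\label{lem:beam}
There is a smooth complex field $\psi$ on $[T_1,T_2]$, supported in $|X|\le1$, such that
\begin{align}
 \norm{\mathcal L\psi}_{L^2}&\le\eps^{-C}k_0^{-1/4}\Lambda^{-1/2},\label{eq:residual}\\
 \norm{\nabla\psi}_{L^\infty}&\le\eps^{-o(1)}k_0^{15/8}\Lambda^{5/4}(\im M)^{1/4}.\label{eq:lipschitz}
\end{align}
At $T_2$ we have $\psi=E_1\cdot\nabla\psi^\flat+\psi^\sharp$, with smooth compactly supported fields satisfying
\begin{equation}\label{eq:primitive}
 \norm{\psi^\flat}_{L^1}\le\eps^{-o(1)}b_*\varsigma^{1/4},\qquad\norm{\psi^\sharp}_{L^2}\le\eps^{-C}k_0^{-1/4}\Lambda_2^{-1/2}.
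\end{equation}
There is a smooth, real, divergence--free $w^0$, supported in $|x-vT_1|\le1$, with
\begin{equation}\label{eq:seed}
 \norm{w^0}_{L^2}\lesssim1,\qquad\norm{w^0}_{H^N}\lesssim k_0^{N+1},\qquad\Bigl|\int w^0\cdot\psi(T_1)\,dx\Bigr|\gtrsim1 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The phase.} We work in the region $|\vartheta|,|\sigma|,|z|\le2\ell$. Put
\[
 \varphi=\mu(t)\bigl(\vartheta+\tfrac12M(t)z^2\bigr),\qquad k=k_0\mu .
\]
Then $\im\varphi\ge0$ and, by Lemma~\ref{lem:riccati},
\begin{equation}\label{eq:coercive}
 k(|\vartheta|+z^2)\le\eps^{-C}|k_0\varphi| .
\end{equation}
The covector $\xi=\nabla\varphi/\mu=d\vartheta+Mz\,dz$ equals $n_0+o(1)$, and its derivatives are $\mathcal O(\eps^{-C})$. It is complex, but $H$ is holomorphic in $\xi$. The error in the eikonal equation is
\begin{align*}
 \mathcal R&:=\partial_t^v\varphi+H(t,X,\nabla\varphi)\\
 &=\frac{d\mu}{dt}\bigl(\vartheta+\tfrac12Mz^2\bigr)+\frac\mu2\frac{dM}{dt}z^2+\mu\,h(t,\vartheta,\sigma,z,Mz).
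\end{align*}
By \eqref{eq:rest}, $h(t,0,\sigma,z,\varpi)$ vanishes to second order in $(z,\varpi)$ for every $\sigma$. On the central ray, the coefficient of $\vartheta$ in $\mathcal R$ vanishes because $d\mu/dt=-h_\vartheta\mu$, and that of $z^2$ vanishes by \eqref{eq:riccati}. The Taylor formula and \eqref{eq:coercive} therefore give
\begin{equation}\label{eq:eikonal}
 |k_0\mathcal R|\le\eps^{-C}k\ell(|\vartheta|+z^2)\le\eps^{-C}\ell\,|k_0\varphi| .
\end{equation}

\emph{The amplitude.} Write $\mathcal L=\partial_t^v+\mathcal H(t,X,\nabla)$. The matrix $\mathcal H(t,X,\xi)$ has the simple eigenvalue $H$. Let $r$ and $l$ be right and left eigenvectors with $l\cdot r=1$, analytic in $(\bar D,\xi)$, and evaluate them at $\xi=\nabla\varphi/\mu$. We normalise them so that $r=(Ke_0,b_0)+o(1)$. Let $\mathfrak c$ be a cut--off in $(\vartheta,\sigma,z)/\ell$ which is supported in our region and equals $1$ for $|\vartheta|,|\sigma|,|z|\le\ell$. Let $a(t)\ne0$ solve $da/dt=-a\,(l\cdot\mathcal Lr)|_{\vartheta=\sigma=z=0}$, and put
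\[
 \Psi_0=a\,\mathfrak c\,r,\qquad\Psi_1=-\mu^{-1}(\mathcal H-H)^{-1}\bigl(\mathcal L\Psi_0-(l\cdot\mathcal L\Psi_0)r\bigr),
\]
where the inverse is taken on the kernel of $l$. Since $l\cdot(\partial_{\xi_i}\mathcal H)r=\partial_{\xi_i}H$,
\[
 l\cdot\mathcal L\Psi_0=\mathfrak c\Bigl(\frac{da}{dt}+a\,l\cdot\mathcal Lr\Bigr)+a\,(\partial_t^v+\nabla_\xi H\cdot\nabla)\mathfrak c .
\]
The first term is $\mathcal O(\eps^{-C}\ell|a|)$. By \eqref{eq:rest}, the second is $\mathcal O(\eps^{-C}\ell^{-1}(|\vartheta|+|z|)|a|)$. Using \eqref{eq:coercive}, we obtain
\begin{equation}\label{eq:amplitudes}
\begin{gathered}
 |l\cdot\mathcal L\Psi_0|\le\eps^{-C}k_0^{-1/4}|a|\jap{k_0\varphi},\\
 |\Psi_1|+\ell\,|\nabla_{t,x}\Psi_1|\le\eps^{-C}(\mu\ell)^{-1}|a| .
\end{gathered}
\end{equation}

Let $F(h)=\int e^{i\rho h}a_2(\rho)\,d\rho$, where $a_2\in C_c^\infty(1,2)$ has integral $1$, and let $F_1$ be the primitive obtained by inserting $(i\rho)^{-1}$. Both decay rapidly in $\im h\ge0$, with all derivatives. Define
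\[
 \psi=F(k_0\varphi)\Psi_0+k_0^{-1}F_1(k_0\varphi)\Psi_1 .
\]
Since $\partial_t^v\varphi+\mathcal H(\nabla\varphi)=\mathcal R+\mu(\mathcal H-H)$, we find
\[
 \mathcal L\psi=k_0\mathcal R\,F'\,\Psi_0+F\bigl((l\cdot\mathcal L\Psi_0)r+\mathcal R\Psi_1\bigr)+k_0^{-1}F_1\,\mathcal L\Psi_1 .
\]
By \eqref{eq:eikonal} and \eqref{eq:amplitudes},
\begin{equation}\label{eq:pointwise}
 |\mathcal L\psi|+|\psi-F\Psi_0|\le\eps^{-C}k_0^{-1/4}|a|\jap{k_0\varphi}^{-2},\qquad|\nabla\psi|\lesssim k|a| .
\end{equation}

\emph{The size of the beam.} In our region the Jacobian is $j(t)(1+o(1))$. Use $k(\vartheta+\frac12\re M\,z^2)$ and $(k\im M)^{1/2}z$ as variables of integration. The set on which they are at most $1$, and $|\sigma|\le\ell$, lies in $\{\mathfrak c=1\}$. Hence
\begin{equation}\label{eq:volume}
 \int|F(k_0\varphi)\mathfrak c|^2dx\asymp\int_{\operatorname{supp}\mathfrak c}\jap{k_0\varphi}^{-2}dx\asymp\mathcal V:=j\,\ell\,k^{-3/2}(\im M)^{-1/2}.
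\end{equation}
It follows that $\norm\psi_{L^2}^2\asymp|a|^2\mathcal V$ and $\norm{\mathcal L\psi}_{L^2}\le\eps^{-C}k_0^{-1/4}\norm\psi_{L^2}=o(\delta)\norm\psi_{L^2}$.

Now let $\mathcal E=\int\bar\psi_E\cdot\bar K^{-1}\psi_E+|\psi_H|^2$, where the bar on $\psi_E$ denotes complex conjugation. Then
\[
 \frac{d\mathcal E}{dt}=-\int\chi\bigl(\partial_t\bar D,\bar K^{-1}\bar\psi_E,\bar K^{-1}\psi_E\bigr)\,dx+o(\delta)\mathcal E .
\]
On the support of $\psi$ we have $X=o(1)$, so that $\partial_t\bar D=\delta(e_0+o(1))$ by \eqref{eq:Phi} and \eqref{eq:local}. Up to a relative error $o(1)$ in $L^2$, the field $\psi$ is $Fa\mathfrak c\,(Ke_0,b_0)$. Hence $\mathcal E=(2+o(1))\norm{Fa\mathfrak c}_{L^2}^2$ and $d\mathcal E/d\tau=-(\kappa+o(1))\mathcal E$. We normalise $a$ by $\mathcal E(T_1)=1$ and conclude that
\[
 \norm\psi_{L^2}=\eps^{o(1)}\Lambda^{-1/2},\qquad|a|=\eps^{o(1)}(\Lambda\mathcal V)^{-1/2}.
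\]
This gives \eqref{eq:residual}. With \eqref{eq:mu}, \eqref{eq:pointwise} and \eqref{eq:volume}, it also gives \eqref{eq:lipschitz}.

\emph{The final and initial times.} As $E_1\cdot\nabla\varphi=\mu$, we take $\psi^\flat=k^{-1}F_1(k_0\varphi)\Psi_0$. Then $\psi^\sharp$ obeys the first bound in \eqref{eq:pointwise}, and
\[
 \norm{\psi^\flat}_{L^1}\lesssim k^{-1}|a|\mathcal V=\eps^{o(1)}k_0^{-15/8}\Lambda^{-9/4}(\im M)^{-1/4}.
\]
At $T_2$, \eqref{eq:Lambda2} and Lemma~\ref{lem:riccati} turn this into \eqref{eq:primitive}.

At $T_1$, consider the divergence--free field $w^c=(-\curl\psi^\flat_H,\curl\psi^\flat_E)$. It equals $Fa\mathfrak c\,(e_0,b_0)+o(1)$ in $L^2$, so that $\int\overline{w^c}\cdot\psi=1+o(1)$. Each derivative costs at most a factor $Ck_0$, since $\eps^{-C}/\ell\le k_0$. Either $\re w^c$ or $\im w^c$ therefore satisfies \eqref{eq:seed}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}~(\ref{it:upper})}

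Let $u$ be the solution with $u(T_1)=\bar u(T_1)+b_*w^0$, and let $w=u-\bar u$.

We first go backwards. By \eqref{eq:parameters} and \eqref{eq:seed}, $\norm{w(T_1)}_{H^N}\lesssim\eps^{3N}$. Also $\int_0^{T_1}\norm{\bar u}_{W^{N+1,\infty}}\lesssim\tau_1=o(\log(1/\eps))$. By Lemma~\ref{lem:energy} and a continuity argument, $u$ exists on $[0,T_1]$, with $\norm w_{H^N}\le\eps^{3N-o(1)}$. By finite speed of propagation, $w(0)$ is supported in $|x|\lesssim T_1=\eps^{-2-o(1)}$. Hence $u(0)=\eps f+w(0)$ is admissible, and
\[
 \norm{w(0)}_{(N)}\le\eps^{N-o(1)},\qquad\norm{u(0)}_{(N)}\le C_f\,\eps,\qquad C_f=\norm f_{(N)}+1 .
\]

We now go forwards. Let $t_\sharp\le T_2$ be the largest time up to which $u$ exists and satisfies $|\nabla u|\le\eps^{-A}$ and $|w|\le\eps^3$. By the continuation criterion, $u$ is smooth on $[0,t_\sharp]$ and slightly beyond, and $t_\sharp>T_1$. On $[0,t_\sharp]$ we have $|u|\lesssim\eps\jap t^{-1/2}$. On $[T_1,t_\sharp]$, Lemma~\ref{lem:growth} gives
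\begin{equation}\label{eq:wL2}
 \norm{w(t)}_{L^2}^2\lesssim\eps^{-1}b_*^2\Lambda(t).
\end{equation}
By \eqref{eq:Lambda2}, $\norm w_{L^2}\le1/k_0$. Thus $\norm w_{L^\infty}\lesssim\norm{\nabla w}_{L^\infty}^{3/5}\norm w_{L^2}^{2/5}\lesssim\eps^4$, so the bound $|w|\le\eps^3$ is not attained. Either $\norm{\nabla u(t_\sharp)}_{L^\infty}=\eps^{-A}$, or $t_\sharp=T_2$. We exclude the second case.

Suppose that $t_\sharp=T_2$, and integrate \eqref{eq:pairing} over $[T_1,T_2]$. By \eqref{eq:residual} and \eqref{eq:wL2}, the first term contributes at most $\eps^{-C}k_0^{-1/4}b_*=o(b_*)$. By \eqref{eq:lipschitz}, \eqref{eq:wL2}, \eqref{eq:Lambda2} and Lemma~\ref{lem:riccati}, the second contributes at most
\[
 \eps^{-1-o(1)}b_*^2\,k_0^{15/8}\Lambda_2^{9/4}\int_{T_1}^{T_2}(\im M)^{1/4}dt\le\eps^{-1-C_0-o(1)}\varsigma^{1/4}b_*=o(b_*).
\]
So \eqref{eq:seed} implies $|\int w\cdot\psi\,dx|\gtrsim b_*$ at $T_2$. On the other hand, \eqref{eq:primitive} and \eqref{eq:wL2} give, at that time,
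\[
 \Bigl|\int w\cdot\psi\,dx\Bigr|\le\eps^{-o(1)}b_*\varsigma^{1/4}\norm{\nabla w}_{L^\infty}+\eps^{-C}k_0^{-1/4}b_* .
\]
Since $\norm{\nabla w}_{L^\infty}\le2\eps^{-A}$ and $\varsigma^{1/4}\le\eps^{A+2}$, the right--hand side is $o(b_*)$. This is a contradiction.

Hence $\norm{\nabla u(t_\sharp)}_{L^\infty}=\eps^{-A}$. Replacing $\eps$ by $\eps/C_f$ completes the proof. \qed

\section{Application to particular crystals}\label{sec:application}

Since $\Pi_{-v}=\Pi_v$, there are two planes to be considered, namely
\[
 K_1|v_1|D_1\pm K_3|v_3|D_3=0 .
\]
A crystal fails to be genuinely non--linear exactly when $\chi(D,D,D)$ is divisible by $K_1^2v_1^2D_1^2-K_3^2v_3^2D_3^2$, that is, by
\[
 K_1(K_1-K_2)D_1^2-K_3(K_2-K_3)D_3^2 .
\]
Such forms make up a subspace of dimension three in the ten--dimensional space of cubic forms. Both parts of Theorem~\ref{thm:main} apply to every biaxial crystal outside this subspace. Inside it, we claim only part~\eqref{it:lower}.

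In particular, it is enough that the coefficient of $D_2^3$ does not vanish. For plane waves travelling along the first or the third principal axis, this is one of the two conditions under which \cite{CP} obtains shocks. It is also enough that $\chi(D,D,D)$ is a non--zero multiple of $D_1D_2D_3$, which is the form imposed by the orthorhombic point group $222$. For all these crystals, small three--dimensional waves are uniformly regular up to times of order $\eps^{-2}\log^2(1/\eps)$, and no longer.

\end{document}
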